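# No Anosov diffeomorphisms on products with a hyperbolic surface or a rigid aspherical manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed hyperbolic surface, or a closed aspherical manifold of positive dimension whose fundamental group has trivial centre and torsion outer automorphism group. We prove that $M\times N$ supports no Anosov diffeomorphism, for every closed manifold $N$. Transitivity is not assumed. This solves two problems of Gogolev and Lafont, on products of surfaces and on nonpositively curved locally symmetric spaces.

## 1. Introduction

All manifolds are smooth and connected. Cohomology has real coefficients unless stated otherwise.

### Previous results

Gogolev and Lafont [GL] proved that $M\times N$ supports no Anosov diffeomorphism if $N$ is an infranilmanifold and $M$ is a closed aspherical manifold whose fundamental group $\Gamma$ satisfies three conditions: $\Gamma$ is Hopfian, $\mathrm{Out}(\Gamma)$ is finite, and the maximal nilpotent subgroups of $\Gamma$ have trivial intersection. Neofytidis [N2] weakened these conditions to: $\mathrm{Out}(\Gamma)$ is finite and $\Gamma$ has trivial centre. His theorem still requires $N$ to be an infranilmanifold.

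For $M$ negatively curved and $N$ a rational homology sphere, Neofytidis [N1] excluded transitive Anosov diffeomorphisms with orientable invariant bundles. Other products with spheres are treated in [GRH].

Surface groups have infinite outer automorphism groups, and [GL, §7.2] poses two problems:

1. Show that a product of two surfaces, one of genus at least two, supports no Anosov diffeomorphism.
2. Show that a closed nonpositively curved locally symmetric manifold with an Anosov diffeomorphism is finitely covered by a torus.

The first is also the case left open in the study of geometric 4-manifolds in [N3]. The best partial result known to me is due to D. Zhang [Z]. On a product of two hyperbolic surfaces, it excludes Anosov diffeomorphisms that are transitive, have global product structure, and are homotopic to a product of pseudo-Anosov maps.

### New results

**Main Theorem.** *Let $M$ be a closed aspherical manifold of positive dimension such that either*

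*(a) $\pi_1M$ has trivial centre and $\mathrm{Out}(\pi_1M)$ is a torsion group, or*

*(b) $M$ is a surface with $\chi(M)<0$.*

*Let $N$ be any closed manifold. Then no closed manifold with a finite cover homotopy equivalent to $M\times N$ supports an Anosov diffeomorphism.*

Part (a) removes every hypothesis on $N$ from the theorems of [GL] and [N2]. Part (b) solves Problem 1 and takes up most of the paper.

**Corollary 1.** *If $M$ is closed and aspherical, $\dim M\ge2$, and $\pi_1M$ is Gromov hyperbolic, then $M\times N$ supports no Anosov diffeomorphism for any closed $N$. This applies to every closed negatively curved $M$.*

**Corollary 2.** *A closed nonpositively curved locally symmetric manifold that supports an Anosov diffeomorphism is flat, and so is finitely covered by a torus.*

**Corollary 3.** *A closed 4-manifold that carries a Thurston geometry and supports an Anosov diffeomorphism is flat.*

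### Method

Part (a) follows from a gap in the spectrum of $f^*$ on cohomology. The idea of this gap goes back to Shub–Williams [SW] and Ruelle–Sullivan [RS]; see also [Ga].

For (b), the hard case is when the induced surface map has a pseudo-Anosov piece. We attach a closed current to each prong of a singularity, or of a region complementary to the pseudo-Anosov pieces. The construction is modelled on [RS] and on Green currents in complex dynamics [DS]. Cohomology forces the supports for adjacent stable and unstable prongs to meet. Positivity of intersections keeps the supports for nonadjacent prongs apart. A linear relation among the currents makes these two facts incompatible.

## 2. Two estimates and a spectral gap

Let $f$ be an Anosov diffeomorphism of a closed manifold $X$. Since the Anosov property is $C^1$-open, we take $f$ to be $C^\infty$. In this section $E^u$ and $E^s$ are oriented and $f$ preserves their orientations. Put
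$$u=\dim E^u,\qquad J_n(x)=\det\big(Df^n|E^u_x\big)>0 .$$
Every fixed point of $f^n$, $n\ge1$, has index $(-1)^u$.

Decompose the exterior powers of $TX$ into the summands $\Lambda^iE^u\otimes\Lambda^jE^s$. Each summand other than $\Lambda^uE^u$ omits an expanding direction or contains a contracting one. Hence there are $C>0$ and $\theta<1$ such that, for all forms $\alpha$ and all $n\ge0$,
$$|f^{n*}\alpha|(x)\le C J_n(x)\,|\alpha|(f^nx), \tag{1}$$
$$|f^{n*}\alpha|(x)\le C\theta^n J_n(x)\,|\alpha|(f^nx)\quad\text{if }\deg\alpha\ne u\text{ or }\alpha|_{\Lambda^uE^u}=0 . \tag{2}$$

Fix a small $\varepsilon>0$. Call a Borel set $B$ **$n$-small** if $\operatorname{diam}f^jB\le\varepsilon$ for $0\le j\le n$. Then
$$\int_BJ_n\,d\mathrm{vol}\le C\qquad\text{for every $n$-small }B. \tag{3}$$
To see this, place $B$ in a small chart foliated by parallel $u$-discs $D$ tangent to the unstable cone field. By the graph transform, $f^n(B\cap D)$ lies in a disc of uniformly bounded volume. The Jacobian of $f^n|D$ is uniformly comparable to $J_n$, because projection to $E^u$ along $E^s$ commutes with $Df$ and has bounded distortion on planes in the cone. Fubini's theorem gives (3).

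Estimates (1)–(3) also hold for lifts of $f$ to covering spaces, with the lifted metric.

We use the standard formula [KH, §18.5]
$$h_{\rm top}(f|K)=\limsup_n \tfrac1n\log\#\mathrm{Fix}(f^n|K), \tag{4}$$
valid for every nonempty compact locally maximal hyperbolic set $K$ of a diffeomorphism.

**Proposition 2.1.** *The spectral radius $r$ of $f^*$ on $H^*(X)$ is attained only in degree $u$.*

*Proof.* All fixed points of $f^n$ have the same index, so the Lefschetz formula and (4) give $h_{\rm top}(f)\le\log r$. Thus $X$ is covered by $r^ne^{o(n)}$ sets that are $n$-small. By (2) and (3), a closed form $\alpha$ of degree $k\ne u$ satisfies $\|f^{n*}\alpha\|_{L^1}\le(\theta r)^ne^{o(n)}$. Pairing with closed forms of complementary degree shows that the spectral radius on $H^k(X)$ is at most $\theta r$. ∎

## 3. Reduction to a map of $M$, and proof of (a)

Suppose the Main Theorem fails. Given any finite cover, some iterate of a diffeomorphism lifts to it [GL, Lemma 6.1]. So we have an Anosov diffeomorphism $f:X\to X$ and a smooth homotopy equivalence
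$$h=(p,q):X\to M\times N,$$
with smooth homotopy inverse $h'$. Write $\pi_1X=\Gamma\times\pi_1N$, where $\Gamma=\pi_1M$. In both cases (a) and (b), $\Gamma$ has trivial centre. Let $\Phi$ be an automorphism of $\pi_1X$ induced by $f$.

**Lemma 3.1.** *Some positive power of $\Phi$ preserves the subgroup $\pi_1N$.*

*Proof.* The group $\Gamma$ is torsion-free, and a product of $k$ nontrivial torsion-free groups contains $\mathbb Z^k$. So $\Gamma=\Gamma_1\times\dots\times\Gamma_k$ with $k\le\dim M$ and each $\Gamma_i$ nontrivial, centreless and directly indecomposable.

Each $\Gamma_i$ is a retract of $\Gamma$, hence of type FP. By the Künneth formula, $H^*(\Gamma_i;\mathbb F_2\Gamma_i)$ is one-dimensional. So $\Gamma_i$ is an infinite Poincaré duality group over $\mathbb F_2$ [Bi], and $H_d(\Gamma_i;\mathbb F_2)\neq0$ for some $d>0$.

Fix $L=\Gamma_i$. Write $\pi_1X=L\times C_i$, where $C_i$ is the product of $\pi_1N$ and the other factors, and let $\mathrm{pr}$ be the projection to $L$. The groups $\mathrm{pr}(\Phi^nL)$ and $\mathrm{pr}(\Phi^nC_i)$ commute and generate $L$. Their intersection is central, so $L$ is their direct product and one of them is trivial. (This is the usual Krull–Schmidt argument, also used in [N2].)

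If $\mathrm{pr}(\Phi^nL)\ne1$, then $\Phi^nC_i\subset C_i$, and $L$ does not commute with $\Phi^nL$. Exchanging the two decompositions gives $C_i\subset\Phi^nC_i$. Hence either a positive power of $\Phi$ preserves $C_i$, or $\mathrm{pr}(\Phi^nL)=1$ for all $n\ne0$.

Assume the latter. Choose maps $e:BL\to X$ and $g:X\to BL$ inducing the inclusion and $\mathrm{pr}$; the map $e$ exists because $M$ is aspherical. Then $ge\simeq\mathrm{id}$, while $gf^ne$ is null-homotopic for $n\neq0$. Take $0\ne z\in H_d(L;\mathbb F_2)$. Applying the maps $g_*f_*^{-m}$ shows that the classes $f^n_*e_*z$, $n\in\mathbb Z$, are linearly independent. This is impossible, since $X$ is compact.

So a power of $\Phi$ preserves every $C_i$, and hence $\bigcap_i C_i=\pi_1N$. ∎

Replace $f$ by this power. Then pass to the cover corresponding to the kernel of $\pi_1X\to H_1(X;\mathbb F_2)$. The map $f$ lifts to it, and $E^u$, $E^s$ become orientable. The cover is homotopy equivalent to the product of the corresponding covers of $M$ and $N$, which are orientable.

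Rename these covers $X,M,N$ and square $f$. The assumptions of §2 now hold, and
$$p\circ f\simeq\varphi\circ p \tag{5}$$
for a homotopy equivalence $\varphi$ of $M$. We remain free to replace $f$ and $\varphi$ by powers.

**Lemma 3.2.** *The map $\varphi^*$ on $H^*(M)$ has an eigenvalue off the unit circle.*

*Proof.* By (5), the ideals $\mathcal F^i=p^*H^{\ge i}(M)\cdot H^*(X)$ are $f^*$-invariant. Let $B$ be the induced map on $\mathcal F^0/\mathcal F^1=H^*(N)$. On $\mathcal F^i/\mathcal F^{i+1}=H^i(M)\otimes H^*(N)$, the map $f^*$ acts as $\varphi^*\otimes B$.

Let $B$ attain its spectral radius on $H^j(N)$. If all eigenvalues of $\varphi^*$ have modulus one, then $f^*$ attains its spectral radius in both degrees $j$ and $j+\dim M$. This contradicts Proposition 2.1. ∎

**Proof of (a).** A power of the induced automorphism of the original group $\Gamma$ is conjugation by some $\gamma\in\Gamma$. A power of $\gamma$ lies in the finite-index subgroup to which we passed. So a power of $\varphi$ is homotopic to the identity, contradicting Lemma 3.2. ∎

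From now on we are in case (b). Write $M=\Sigma=\mathbb H^2/\Gamma$, with $\Gamma$ now the group of the cover, and take $\varphi$ to be an orientation-preserving homeomorphism. Multitwists act unipotently on cohomology. By Lemma 3.2 and the Nielsen–Thurston classification, a power of $\varphi$ therefore has a pseudo-Anosov piece.

## 4. Saddles on surfaces

Let $\Delta<\Gamma$ be finitely generated and of infinite index, possibly trivial. Let $\Omega_\Delta\subset\partial\mathbb H^2$ be its domain of discontinuity. The surface $S=\mathbb H^2/\Delta$ is the interior of the compact surface
$$\bar S=(\mathbb H^2\cup\Omega_\Delta)/\Delta=S\cup\partial S .$$
If two sequences in $S$ stay at bounded distance and one converges to a point of $\partial S$, then so does the other, to the same point. A homeomorphism $\phi:S\to S$ lifting $\varphi$ extends to $\bar S$.

Call $\phi$ a **saddle** if the following hold.

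* **(S1)** It preserves each circle of $\partial S$. On each circle it has finitely many fixed points, at least four, which are alternately attracting (*sinks*) and repelling (*sources*).
* **(S2)** Each sink has a decreasing basis of open neighbourhoods $U_k$ in $\bar S$ with $\phi(U_k)\subset U_{k+1}$ and $\operatorname{dist}\big(\phi(U_k\cap S),\,S\setminus U_{k+1}\big)\to\infty$. The same holds for the sources and $\phi^{-1}$.
* **(S3)** It acts unipotently on $H_*(S)$.

Positive powers of a saddle are saddles for the corresponding powers of $\varphi$. When $S=\mathbb H^2$, conjugating a saddle by a lift of a power of $\varphi$ gives a saddle.

Write $P^+$ for the set of sinks and $P^-$ for the set of sources. For $a\in P^+$, let $I_a$ be the component of $\partial S\setminus P^-$ containing $a$. For $b\in P^-$, let $I'_b$ be the component of $\partial S\setminus P^+$ containing $b$. These arcs are $\phi$-invariant. They intersect exactly when $a$ and $b$ are **adjacent**, meaning consecutive fixed points on one circle.

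We recall the standard facts of Nielsen–Thurston theory that we need [FLP, CB, HT, Mi, Le]. After an isotopy and passage to a power, $\varphi$ is pseudo-Anosov on finitely many disjoint essential subsurfaces, called pieces, and is isotopic to a multitwist on the rest. We may assume that it fixes all singularities and prongs, including the prongs issuing from the boundary curves of the pieces. Every such curve has prongs, and stable and unstable prongs alternate. Moreover:

* Periodic points are dense in each piece.
* In $\mathbb H^2$, nonsingular leaves and prongs lie at uniformly bounded Hausdorff distance from geodesics and geodesic rays.
* Suppose a lift of a positive power of $\varphi$ fixes an interior point of a lifted piece and each prong at that point. (A regular point has four prongs.) Then its fixed points on $\partial\mathbb H^2$ are exactly the endpoints of these prongs. Unstable endpoints attract and stable endpoints repel.
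* If instead the lift preserves a boundary line of a lifted piece and each prong issuing from it, the same description holds on the open arc of $\partial\mathbb H^2$ cut off by that line on the side of the piece.

**Proposition 4.1.** *After replacing $\varphi$ by a power, there is a saddle $\phi:S\to S$ with these properties.*

1. *Every circle of $\partial S$ contains at least three sinks.*
2. *For each sink $a$ there is a saddle $\gamma_a:\mathbb H^2\to\mathbb H^2$ with exactly two sources. They bound a closed arc $D_a\subset\Omega_\Delta$ that projects homeomorphically onto a neighbourhood of $a$ in $I_a$.*
3. *For each source $b$ there is a saddle $\gamma'_b:\mathbb H^2\to\mathbb H^2$ with exactly two sinks. They bound a closed arc $D'_b\subset\Omega_\Delta$ that projects homeomorphically onto a neighbourhood of $b$ in $I'_b$.*

*Proof.* We first verify (S2) at the endpoint $\tilde a$ of an unstable prong that is invariant under a lift $\tilde\phi$ to $\mathbb H^2$. Take nonsingular stable leaves $\ell_0,\ell_1$ crossing the prong, with $\ell_1$ strictly between $\ell_0$ and $\tilde\phi\ell_0$. Put $\ell_{k+2}=\tilde\phi\ell_k$.

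The transverse measure of the leaves separating $\ell_k$ from $\ell_{k+1}$ grows exponentially. By compactness of $\Sigma$, the leaves separating two points at bounded distance have bounded measure. Hence $\operatorname{dist}(\ell_k,\ell_{k+1})\to\infty$. Let $U_k$ be the component of $\overline{\mathbb H}{}^2\setminus\bar\ell_k$ containing $\tilde a$. These sets shrink to $\tilde a$, and $\tilde\phi U_k=U_{k+2}$. This proves (S2). If $\tilde a\in\Omega_\Delta$, then $U_k$ embeds in $\bar S$ for large $k$, so (S2) descends to $S$. Sources are treated symmetrically.

Suppose $\varphi$ is pseudo-Anosov on all of $\Sigma$. Since $\chi(\Sigma)<0$, it has a singularity with at least three unstable prongs. Take $S=\mathbb H^2$ and the lift $\phi$ fixing a lift of this singularity.

Otherwise let $Y$ be a component of the closure of the complement of the pieces; it may be an annulus. Every boundary curve of $Y$ borders a piece. By residual finiteness, choose a characteristic finite-index subgroup $\Delta<\pi_1Y$ containing neither $c$ nor $c^2$ for any boundary curve $c$. Lift $\varphi$ to a homeomorphism $\phi$ of $S$ that preserves the compact core covering $Y$. A power of $\phi$ is homotopic to a multitwist on this core, which gives (S3). A further power preserves every boundary curve of the core and every prong issuing from it. The last fact above then gives (S1). Each boundary curve of the core covers its image with degree at least three, which gives property 1.

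For property 2, lift $a$ to the endpoint $\tilde a$ of an unstable prong. Choose a regular periodic point near an interior point of that prong. Its stable leaf $\ell_0$ is nonsingular and crosses the prong. Let $\gamma_a$ be a lift of a power of $\varphi$ fixing this point and its four prongs. It is a saddle whose sources are the endpoints of $\ell_0$. Let $D_a$ be the closed arc between them containing $\tilde a$. By the first two paragraphs, $D_a$ lies in the basin of $\tilde a$ under the lift of $\phi$ fixing $\tilde a$. This basin projects homeomorphically to $I_a$.

Property 3 is symmetric. Finally, take powers so that these finitely many saddles all lift the same power of $\varphi$. ∎

## 5. Growth near a saddle

Let $X_S\to X$ be the pullback of $S\to\Sigma$ under $p$, and put $\tilde X=X_{\mathbb H^2}$. We keep the names $h=(p,q)$ and $h'$ for the lifted maps between $X_S$ and $S\times N$. They are proper, and we choose them to be inverse up to *bounded homotopy*, meaning a homotopy whose tracks have bounded diameter.

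By (5), each lift $\phi:S\to S$ determines a lift $F:X_S\to X_S$ of $f$, with $pF$ boundedly homotopic to $\phi p$. We call $F$ a saddle if $\phi$ is one.

Compactify $X_S$ by adding $\partial S$, with $x_k\to z\in\partial S$ when $p(x_k)\to z$. Then $F$ extends to a homeomorphism that equals $\phi$ on $\partial S$. By (S2), each sink of a saddle has arbitrarily small open neighbourhoods in this compactification that are forward invariant under $F$ and are attracted to the sink. The same holds for the sources and $F^{-1}$.

Say that $Z\subset X_S$ **ends in** $E\subset\partial S$ if $\bar Z\cap\partial S\subset E$. Bounded neighbourhoods of $Z$ then also end in $E$. Two closed sets ending in disjoint sets have compact intersection.

Identify $H^*(\tilde X)$ with $H^*(N)$ by $q^*$. Deck transformations act trivially, so **all lifts of $f$ to $\tilde X$ induce the same ring automorphism $A$ of $H^*(N)$**. Let $\rho\ge1$ be its spectral radius.

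The map $A$ acts by $\pm1$ in top degree. By Poincaré duality, $A^{-1}$ also has spectral radius $\rho$. So every statement below has a time-reversed version for $f^{-1}$, with the same $\rho$. We choose $\theta$ to work for both directions of time.

**Lemma 5.1.** *If $F$ is a saddle, then $\#\mathrm{Fix}(F^n)\le C\rho^n$.*

*Proof.* We use the homotopy, commutativity and product properties of the fixed point index [Do, VII.5].

Fix $n\ge1$. The function $d(z,\phi^nz)$ tends to infinity as $z\to\partial S$. Near the boundary fixed points this follows from (S2), and elsewhere from continuity on $\bar S$. So fixed point sets stay in a compact set during each of the bounded homotopies below.

Double $\bar S$ along its boundary. Sinks and sources have index one for the doubled map, so the Lefschetz formula gives
$$2\operatorname{ind}(\phi^n|S)+\#P^++\#P^-=2L(\phi^n|\bar S).$$
By (S3), $\operatorname{ind}(\phi^n|S)$ is independent of $n$.

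Next, $\operatorname{ind}(F^n)=\operatorname{ind}(h'hF^n)=\operatorname{ind}(hF^nh')$. The last map is boundedly homotopic to a map $(z,y)\mapsto(\phi^nz,g_z(y))$ of $S\times N$, where each $g_z$ induces $A^n$. Perturb $\phi^n$ to have finitely many nondegenerate fixed points, and deform $g_z$ to be independent of $z$ near each of them. The product property gives
$$\operatorname{ind}(F^n)=\operatorname{ind}(\phi^n|S)\sum_j(-1)^j\operatorname{tr}\big(A^n|H^j(N)\big).$$
The left side is $(-1)^u\#\mathrm{Fix}(F^n)$. ∎

**Lemma 5.2.** *Let $F$ be a saddle.*

*(i) If $Z$ ends in $P^-$, so does $\bigcup_{n\ge0}F^{-n}Z$.*

*(ii) Let $Q\subset X_S$ be compact, and let $Z\subset X_S$ be closed with $\bar Z\cap P^+=\emptyset$. All orbit segments $x,Fx,\dots,F^nx$ with $x\in Q$ and $F^nx\in Z$ lie in one compact set $Q'$.*

*(iii) For such $Q$ and $Z$, the set $Q\cap F^{-n}Z$ is covered by $\rho^ne^{o(n)}$ sets that are $n$-small.*

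*Proof.* In both (i) and (ii), choose a forward invariant open neighbourhood $U$ of $P^+$ disjoint from $\bar Z$.

(i) A point $z\in\partial S\setminus P^-$ enters $U$ after finitely many steps, without meeting $\bar Z$. The same is true of a neighbourhood of $z$. That neighbourhood is therefore disjoint from the union.

(ii) By the time reverse of (i), the set $\bigcup_{n\ge0}F^nQ$ ends in $P^+$. Let $Q'$ be its closure minus $U$.

(iii) Let $K$ be the complement, in the compactification, of the forward basins of the sinks and the backward basins of the sources. It is a compact invariant subset of $X_S$ and contains every other such subset. So it is a locally maximal hyperbolic set. If it is nonempty, (4) and Lemma 5.1 bound its entropy by $\log\rho$.

Given $\eta>0$, choose $m\ge1$ and a cover of $K$ by at most $(\rho e^\eta)^m$ open $m$-small sets. By compactness there is $k$ such that these sets cover every point $y$ with $F^jy\in Q'$ for all $|j|\le k$.

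For an orbit segment of length $n$ in $Q'$, record a member of this cover at the times $k,k+m,k+2m,\dots$ not exceeding $n-k$. At the first and last $k+m$ times, record a member of a fixed finite cover of $Q'$ by sets of diameter at most $\varepsilon$. The points with a given record form an $n$-small set, and there are at most $C_\eta(\rho e^\eta)^n$ records. ∎

Combine this lemma with (1)–(3). If $\alpha$ is a continuous form vanishing near $P^+$ and $Q$ is compact, then
$$\|F^{n*}\alpha\|_{L^1(Q)}\le\rho^ne^{o(n)}, \tag{6}$$
$$\|F^{n*}\alpha\|_{L^1(Q)}\le(\theta\rho)^ne^{o(n)}\quad\text{if }\deg\alpha\ne u\text{ or }\alpha|_{\Lambda^uE^u}=0. \tag{7}$$

## 6. Positivity of intersections

For a saddle $G$ of $\tilde X$, let $\mathcal S(G)$ be the set of points $y$ with the following property: for every neighbourhood $U$ of $y$ there is a compact set $Q$ with
$$\liminf_{n\to\infty}\frac1n\log\int_{U\cap G^{-n}Q}J_n\,d\mathrm{vol}\ \ge\ \log\rho .$$
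Define $\mathcal U(G)$ in the same way with time reversed.

If $H$ is a lift of $f^k$, $k\in\mathbb Z$, then $(J_n\circ H)/J_n$ is bounded above and below by positive constants, uniformly in $n$. Therefore
$$\mathcal S(HGH^{-1})=H\mathcal S(G),\qquad \mathcal U(HGH^{-1})=H\,\mathcal U(G). \tag{8}$$

We need a smoothing operator of de Rham type. Let $\nu^u$ be the continuous $u$-form with kernel $E^s$ that restricts to the volume form of $E^u$. Define $\nu^s$ symmetrically, and orient $X$ by $\nu^u\wedge\nu^s$. Note that $f^{n*}\nu^u=J_n\nu^u$.

Choose smooth vector fields $Y_1,\dots,Y_m$ spanning $TX$, and let $\tau_t$ be the time-one map of $\sum t_iY_i$. Let $\mu$ be a smooth probability density on $\mathbb R^m$, positive at $0$ and with small support. On $X$ and its covers, put
$$R\alpha=\int\tau_t^*\alpha\;\mu(t)\,dt .$$
The map $(x,t)\mapsto(x,\tau_tx)$ is a submersion for small $t$. If the support of $\mu$ is small enough, we obtain the following properties, for some $c,\delta>0$.

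* The operator $R$ has smooth kernel and commutes with $d$. Also $|R\alpha|(x)\le C\|\alpha\|_{L^1(B(x,1))}$.
* The image of $\mu(t)\,dt$ under $t\mapsto\tau_tx$ has density at least $c$ on $B(x,3\delta)$.
* For $t\in\operatorname{supp}\mu$ we have $\tau_t^*\nu^u\wedge\nu^s\ge c\,\mathrm{vol}$.

The constant $\delta$ does not depend on any choice of saddle.

**Proposition 6.1.** *Let $G,G'$ be saddles of $\tilde X$. Suppose that the sources of $G$ lie in one closed arc of $\partial\mathbb H^2$, and the sinks of $G'$ lie in a disjoint closed arc. Then $d(y,y')\ge\delta$ for all $y\in\mathcal S(G)$ and $y'\in\mathcal U(G')$.*

*Proof.* Suppose $d(y,y')<\delta$. Let $Q,Q'$ be the compact sets given by the definitions for the neighbourhoods $B(y,\delta)$ and $B(y',\delta)$.

Approximating $\nu^u$ and cutting off, choose a smooth compactly supported $u$-form $\alpha$ that is nonnegative on $E^u$ everywhere and positive on $E^u$ over $Q$. Choose $\alpha'$ similarly for $E^s$ and $Q'$. Put
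$$\kappa_n=G^{n*}\alpha,\qquad\kappa'_n=(G'^{-n})^*\alpha',\qquad i_n=\int_{\tilde X}R\kappa_n\wedge\kappa'_n .$$
By Lemma 5.2(i), all $R\kappa_n$ are supported in one closed set $Z$ ending in the sources of $G$. Likewise all $\kappa_n'$ are supported in one closed set $Z'$ ending in the sinks of $G'$. Bounded neighbourhoods of $Z$ and $Z'$ have relatively compact intersection. So all the integrals below are taken over a fixed compact set.

*Lower bound.* Write $\alpha=w\nu^u+\alpha^\perp$, where $w\ge0$ and $\alpha^\perp$ vanishes on $\Lambda^uE^u$. Then
$$\kappa_n=w_n\nu^u+G^{n*}\alpha^\perp,\qquad w_n=(w\circ G^n)J_n .$$
Decompose $\kappa'_n$ in the same way, with leading term $w_n'\nu^s$. By (6) and (7), the terms of $i_n$ that involve a remainder are at most $\theta^n\rho^{2n}e^{o(n)}$ in absolute value. By the last two properties of $R$, the leading term is at least
$$c^2\int_{B(y,\delta)}w_n\int_{B(y',\delta)}w'_n\ \ge\ \rho^{2n}e^{-o(n)} .$$
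Thus $i_n\ge\rho^{2n}e^{-o(n)}$ for large $n$.

*Upper bound.* Choose $c_0$ such that $d(ph'(z,x),z)\le c_0$ for all $(z,x)\in\mathbb H^2\times N$. Let $B$ be the closed $c_0$-neighbourhood of $p(Z)$, and let $B'=p(Z')$. Take a geodesic separating the two arcs in the hypothesis. Outside a compact set, $B$ and $B'$ lie on opposite sides of it.

Each of the two sets can be pushed entirely to its own side by a compactly supported isotopy. Composing one isotopy with the inverse of the other gives a compactly supported smooth isotopy $\lambda_t$ of $\mathbb H^2$ with $\lambda_0=\mathrm{id}$ and $\lambda_1(B')\cap B=\emptyset$.

The map $\sigma=h'\circ(\lambda_1\times\mathrm{id})\circ h$ satisfies $\sigma(Z')\cap Z=\emptyset$. It is joined to the identity by a smooth bounded homotopy. Let $\mathcal H$ be the associated homotopy operator, so that $\sigma^*-\mathrm{id}=d\mathcal H+\mathcal Hd$. Since $\sigma^*R\kappa_n\wedge\kappa_n'=0$, Stokes' theorem gives
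$$i_n=-\int\mathcal HR\,d\kappa_n\wedge\kappa'_n\ \pm\int\mathcal HR\kappa_n\wedge d\kappa'_n .$$
On a compact set, the supremum of $|\mathcal HR\xi|$ is bounded by a constant times the $L^1$ norm of $\xi$ on a larger compact set. Apply (6) to $\kappa_n,\kappa_n'$ and (7) to $d\kappa_n,d\kappa_n'$. We get $|i_n|\le\theta^n\rho^{2n}e^{o(n)}$, which contradicts the lower bound. ∎

## 7. Currents attached to prongs

Let $V\subset H^*(N)$ be the real subspace given by the generalized eigenspaces of $A$ with eigenvalues of modulus $\rho$. Define $V'$ in the same way for $A^{-1}$. These are nonzero graded subspaces, and the Poincaré pairing between them is perfect. We have $\|A^{-n}|V\|=\rho^{-n}e^{o(n)}$.

Choose closed forms $\beta(v)$ on $N$ representing the classes $v\in H^*(N)$, linearly in $v$ and preserving degree. We pull back forms on $N$ by $q$, and functions on $S$ by $p$, without changing notation.

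### Construction

Let $F:X_S\to X_S$ be any saddle, and let $a$ be a sink. Using a collar of $\partial S$, choose an open disc $O_a\subset S$ such that $O_a\cup I_a$ is a neighbourhood of $I_a$ and $\bar O_a\cap\partial S=\bar I_a$. Choose a smooth function $\psi_a$ on $S$, supported in $O_a$ and equal to $1$ near $I_a$. Put
$$\omega_a(v)=d\psi_a\wedge\beta(v).$$
This is a closed form whose support ends in $P^-$. For a source $b$, define $\psi_b'$ and $\omega'_b(v')=d\psi'_b\wedge\beta(v')$ in the same way using $I'_b$. The support of $\omega_b'(v')$ ends in $P^+$.

If $a$ and $b$ are adjacent, then
$$\int_{X_S}\omega_a(v)\wedge\omega'_b(v')=\pm\int_Nv\cup v' \tag{9}$$
for homogeneous $v,v'$. Indeed, $h$ is proper of degree $\pm1$, so it suffices to check that $\int_Sd\psi_a\wedge d\psi'_b=\pm1$. By Stokes' theorem this equals the integral of $\psi_a\,d\psi'_b$ over curves close to $\partial S$. On these curves $d\psi'_b$ is supported near the two endpoints of $I'_b$, and has integral $\pm1$ near each. The function $\psi_a$ is $1$ near the endpoint $a$ and $0$ near the other.

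Since $O_a$ lifts to $\mathbb H^2$, the definition of $A$ gives $F^*\beta(v)-\beta(Av)=d\chi(v)$ on $p^{-1}(O_a)$, for forms $\chi(v)$ depending linearly on $v$. Set
$$\xi_a(v)=F^*\big(\psi_a\beta(v)\big)-\psi_a\beta(Av)-d\big(\psi_a\chi(v)\big).$$
This form vanishes near $I_a$ and near every other component of $\partial S\setminus P^-$, so its support ends in $P^-$. It satisfies $F^*\omega_a(v)=\omega_a(Av)+d\xi_a(v)$. Iterating,
$$F^{n*}\omega_a(A^{-n}v)=\omega_a(v)+d\sum_{l=0}^{n-1}F^{l*}\xi_a(A^{-l-1}v). \tag{10}$$
By Lemma 5.2(i), all the forms in (10) are supported in one closed set ending in $P^-$.

We claim that $V\subset H^{u-1}(N)$. Let $0\ne v\in V$ be homogeneous. Choose $v'$ and an adjacent source $b$ so that (9) is nonzero. By (10) and Stokes' theorem,
$$\int F^{n*}\omega_a(A^{-n}v)\wedge\omega'_b(v')$$
is a nonzero constant. The integrand is supported in a fixed compact set. If $\deg v\ne u-1$, the integral tends to zero by (7). This proves the claim.

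So for $v\in V$ the form $\xi_a(v)$ has degree $u-1$. By (7), the series
$$\zeta_a(v)=\sum_{l\ge0}F^{l*}\xi_a(A^{-l-1}v)$$
converges in $L^1_{\rm loc}$. We obtain closed currents
$$T_a(v):=\lim_{n\to\infty}F^{n*}\omega_a(A^{-n}v)=\omega_a(v)+d\zeta_a(v),\qquad v\in V. \tag{11}$$
Reversing time gives currents $T'_b(v')=\omega'_b(v')+d\zeta'_b(v')$ for $b\in P^-$ and $v'\in V'$.

**Lemma 7.1.** *Let $v\in V$ and $v'\in V'$.*

*(i) $\sum_{a\in P^+}T_a(v)=0$ and $\sum_{b\in P^-}T'_b(v')=0$.*

*(ii) If $a,b$ are adjacent and $\int_Nv\cup v'\ne0$, then the supports of $T_a(v)$ and $T'_b(v')$ meet.*

*(iii) If $S=\mathbb H^2$, then $\operatorname{supp}T_a(v)\subset\mathcal S(F)$ and $\operatorname{supp}T'_b(v')\subset\mathcal U(F)$.*

*Proof.* (i) We have $\sum_a\omega_a(v)=d\big((\sum_a\psi_a-1)\beta(v)\big)$. The primitive has degree $u-1$ and vanishes near $P^+$. Now apply (7) and (11). The second identity is symmetric.

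(ii) The supports of $\omega_a(v),\zeta_a(v)$ end in $P^-$, and those of $\omega'_b(v'),\zeta'_b(v')$ end in $P^+$. So Stokes' theorem applies and gives
$$\int RT_a(v)\wedge T'_b(v')=\int R\omega_a(v)\wedge\omega'_b(v').$$
Let the support of $\mu$ shrink to $0$. The right side tends to the nonzero number (9). If the supports of the two currents were disjoint, they would be at positive distance, since they end in disjoint sets. The left side would then eventually vanish.

(iii) Let $U$ be a relatively compact neighbourhood of a point of $\operatorname{supp}T_a(v)$. Some test form supported in $U$ pairs nontrivially with $T_a(v)$. By (11), (1) and Lemma 5.2(ii), there are a compact set $Q'$ and a constant $c_1>0$ such that
$$c_1\le\|A^{-n}v\|\int_{U\cap F^{-n}Q'}J_n\,d\mathrm{vol}$$
for all large $n$. This is the required growth. The second inclusion is symmetric. ∎

### Nonadjacent prongs

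Now let $F:X_S\to X_S$ correspond to the saddle of Proposition 4.1. Let $G_a,G'_b$ be the saddles of $\tilde X$ corresponding to $\gamma_a,\gamma'_b$, and let $\pi:\tilde X\to X_S$ be the covering map.

**Lemma 7.2.** *For $v\in V$ and $v'\in V'$,*
$$\operatorname{supp}T_a(v)\subset\overline{\bigcup_{n\ge0}F^{-n}\pi\,\mathcal S(G_a)},\qquad \operatorname{supp}T'_b(v')\subset\overline{\bigcup_{n\ge0}F^{n}\pi\,\mathcal U(G'_b)} .$$

*Proof.* By symmetry it suffices to prove the first inclusion. Apply the construction above to $G=G_a$ and its sink in $D_a$. Mark the resulting objects with hats:
$$\hat T(v)=d\hat\psi\wedge\beta(v)+d\hat\zeta(v),\qquad\hat\zeta(v)=\sum_{l\ge0}G^{l*}\hat\xi(A^{-l-1}v).$$
The group $\Delta$ acts properly on $\mathbb H^2\cup\Omega_\Delta$. So $\pi$ is proper on closed sets ending in $D_a$, and all these objects can be pushed forward by summing over sheets. By Lemma 7.1(iii), it suffices to prove that
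$$F^{n*}\pi_*\hat T(A^{-n}v)\longrightarrow T_a(v). \tag{12}$$

We have
$$\pi_*\hat T(v)-\omega_a(v)=d\Big((\pi_*\hat\psi-\psi_a)\beta(v)+\pi_*\hat\zeta(v)\Big).$$
By Proposition 4.1(2), $\pi_*\hat\psi$ equals $1$ near $a$ and $0$ near the other sinks of $F$. So $(\pi_*\hat\psi-\psi_a)\beta(v)$ is a smooth $(u-1)$-form vanishing near $P^+$. By (7), it contributes nothing to the limit (12).

It remains to treat $\pi_*\hat\zeta$. Fix a compact set $Q\subset X_S$, and put $\xi=\hat\xi(w)$ with $w$ in a fixed basis of $V$. All the forms $G^{l*}\xi$ are supported in one closed set $Z$ ending in the endpoints of $D_a$. The closure of $\pi(Z)$ misses $P^+$.

By Lemma 5.2(ii) and properness, the points $y\in Z$ with $\pi(y)\in\bigcup_{n\ge0}F^nQ$ lie in a compact set $Q''$. This set meets each fibre of $\pi$ in boundedly many points. By Lemma 5.2(ii) for $G$, the form $\xi$ is bounded on $\bigcup_{l\ge0}G^lQ''$. So (2) gives
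$$|F^{n*}\pi_*G^{l*}\xi|\le C\theta^{n+l}J_{n+l}\quad\text{on }Q.$$

Use Lemma 5.2(iii) to cover $Q\cap F^{-n}\pi(Z)$ by $n$-small sets $B$, and $Q''\cap G^{-l}(\operatorname{supp}\xi)$ by $l$-small sets $B'$. The sets $B\cap F^{-n}\pi(B')$ cover the part of $Q$ where the form above is nonzero. They are $(n+l)$-small, because any two lifts of $f^j$ to $\tilde X$ differ by a deck isometry. Hence (3) gives, for every $\eta>0$,
$$\|F^{n*}\pi_*G^{l*}\xi\|_{L^1(Q)}\le C_\eta(\theta\rho e^\eta)^{n+l}.$$
Using the bound on $\|A^{-n-l-1}|V\|$ and taking $\theta e^{2\eta}<1$, we conclude that
$$\|F^{n*}\pi_*\hat\zeta(A^{-n}v)\|_{L^1(Q)}\le C'_\eta\sum_{l\ge0}(\theta e^{2\eta})^{n+l}\longrightarrow0 .$$
This proves (12). ∎

**Lemma 7.3.** *If $a$ and $b$ are not adjacent, then $T_a(v)$ and $T'_b(v')$ have disjoint supports.*

*Proof.* Suppose the supports meet. By Lemma 7.2, there are $n,m\ge0$ and lifts $H,H'$ of $F^{-n},F^m$ to $\tilde X$ such that $H\mathcal S(G_a)$ and $H'\mathcal U(G'_b)$ contain points at distance less than $\delta$.

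The sources of $HG_aH^{-1}$ lie in the closed arc $HD_a$, which projects into $I_a$. The sinks of $H'G'_bH'^{-1}$ lie in the closed arc $H'D'_b$, which projects into $I'_b$. Since $I_a\cap I'_b=\emptyset$, these two closed arcs are disjoint. By (8), this contradicts Proposition 6.1. ∎

### Proof of part (b) of the Main Theorem

Choose an adjacent sink $a_1$ and source $b_1$ of $F$. Choose $v\in V$ and $v'\in V'$ with $\int_Nv\cup v'\ne0$. By Lemma 7.1(ii), some point $x$ lies in the supports of both $T_{a_1}(v)$ and $T'_{b_1}(v')$.

By Lemma 7.1(i), $x$ also lies in the support of $T_{a_2}(v)$ for some sink $a_2\ne a_1$, and in the support of $T'_{b_2}(v')$ for some source $b_2\ne b_1$. By Lemma 7.3, each of $a_1,a_2$ is adjacent to each of $b_1,b_2$. These four points are therefore all the fixed points on one circle of $\partial S$. This contradicts Proposition 4.1(1). ∎

## 8. Proofs of the corollaries

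**Corollary 1.** If $\dim M=2$, then $\chi(M)<0$ and (b) applies. If $\dim M\ge3$, then $\pi_1M$ is a torsion-free nonelementary hyperbolic group, so it has trivial centre. Its outer automorphism group is finite by [GL, §7.1]. So (a) applies. ∎

**Corollary 2.** Write the universal cover as $\mathbb R^k\times Y$, with $Y$ a symmetric space of noncompact type. By Eberlein [Eb], a finite cover of the manifold is diffeomorphic to $T^k\times(Y/\Lambda)$ for a torsion-free cocompact lattice $\Lambda$.

Suppose $Y$ is not a point. A further finite cover splits $Y/\Lambda$ as a product of quotients by irreducible lattices. Let $M$ be one of these factors. Its fundamental group has trivial centre. Either $M$ is a hyperbolic surface, or $\mathrm{Out}(\pi_1M)$ is finite by Mostow rigidity. In both cases the Main Theorem applies, with $N$ the product of the torus and the remaining factors. So $Y$ is a point, and the manifold is flat. ∎

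**Corollary 3.** Neofytidis [N3, Theorem 1.1 and the discussion after it] excludes Anosov diffeomorphisms for all geometries other than $\mathbb R^4$, $\mathbb H^2\times\mathbb R^2$ and reducible $\mathbb H^2\times\mathbb H^2$. He assumes transitivity only for manifolds finitely covered by $S^2$-bundles over aspherical surfaces.

Each remaining non-flat manifold is thus finitely covered by a product with a hyperbolic surface factor, or by $S^2\times T^2$. Part (b) excludes the first case. A diffeomorphism of $S^2\times T^2$ preserves the rational line $H^1\cup H^1$ in the plane $H^2$, so its eigenvalues on $H^2$ are $\pm1$. Since $H^1$ has rank two, Poincaré duality shows that its spectral radii on $H^1$ and $H^3$ agree. So the spectral radius is attained in two degrees. All finite covers of $S^2\times T^2$ are again $S^2\times T^2$, so we may orient the invariant bundles and contradict Proposition 2.1. ∎
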